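\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\pp}{\boldsymbol{\psi}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Cameron--Martin Theorem for SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
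We determine all changes of the boundary coordinates that preserve the
measure class of SLE. Let $\psi$ be the conformal welding of the
SLE$(\kappa)$ loop, $\kappa\le4$, and let $\phi_1,\phi_2$ be arbitrary
orientation preserving homeomorphisms of the circle. The laws of
$\phi_1\circ\psi\circ\phi_2$ and $\psi$ are equivalent if $\phi_1$ and
$\phi_2$ belong to the Weil--Petersson class, and are mutually singular in
every other case. For $\psi\circ\phi$ we also find the density, and show that
the relative entropy is exactly $(26-c)/24$ times the Loewner energy of $\phi$
plus twice its electrical thickness, where $c$ is the central charge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The SLE curves~\cite{Sch} are the conformally invariant random curves that
arise as scaling limits of critical interfaces in the plane. Much of their
usefulness comes from the way they respond to a change of coordinates.
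Schramm and Wilson~\cite{SW} showed that a M\"obius transformation carries
SLE$(\kappa)$ to an SLE$(\kappa;\rho)$, and gave the density of the one law
with respect to the other, up to a stopping time. There are similar formulas
for conformal maps defined near the curve~\cite{LSW}, and for analytic changes
of the boundary coordinate in backward SLE~\cite{RZ}. Our goal is to find out
how far this goes. Which changes of the boundary coordinate, with no
smoothness assumed, leave the law of SLE absolutely continuous?

The model for an answer is the Cameron--Martin theorem. Adding a function $h$
with $h(0)=0$ to Brownian motion gives an equivalent law if the energy
$\frac12\int\dot h^2$ is finite. The density is then explicit, and the relative
entropy equals the energy. For every other $h$ the two laws are singular. We
prove the corresponding statements for simple SLE loops.

Let $\D$ be the unit disk, $\T$ its boundary and $\D^*$ its exterior in the
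Riemann sphere. Let $\cS$ be the compact space of univalent maps $f:\D\to\C$
with $f(0)=0$ and $f'(0)=1$. If $f(\D)$ is a bounded Jordan domain and $g$ maps
$\D^*$ conformally onto its exterior, fixing $\infty$, then the homeomorphism
$g^{-1}\circ f$ of $\T$ is called a \emph{welding} of $f$. It is the transition
map between the coordinates which the curve inherits from its two sides. All
circle homeomorphisms below preserve orientation.

\begin{definition}\label{d.weld}
Fix $\kappa\in(0,4]$. Restrict the SLE$(\kappa)$ loop measure~\cite{We,Zh} to
loops separating $0$ from $\infty$. Its quotient by dilations is a finite
measure. Normalize this to be a probability measure, and let $\ff\in\cS$ be the
conformal map onto the inside of the resulting random loop. Let
$\pp=g^{-1}\circ\ff$, where $\arg g'(\infty)$ is uniform and independent of
$\ff$. We call $\pp$ the {\bf SLE$(\kappa)$ welding}. Its law is denoted by
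$\P$, and the law of $\pp\circ\phi$ by $\P^\phi$.
\end{definition}

A homeomorphism $\phi$ of $\T$ is quasisymmetric if it has a quasiconformal
extension to $\D$. It is then a welding $g^{-1}\circ f$ of exactly one
$f=f_\phi\in\cS$. It belongs to the \emph{Weil--Petersson class} $\WP$ if some
quasiconformal extension has complex dilatation in $L^2(\lambda)$, where
$d\lambda=(1-|z|^2)^{-2}dA$ is hyperbolic area. For $\phi\in\WP$ the
\emph{electrical thickness} and the \emph{Loewner energy}~\cite{TT,Wa} are
$$
K(\phi)=\log|g'(\infty)|,\qquad
I(\phi)=\frac1\pi\int_\D\Bigl|\frac{f''}{f'}\Bigr|^2dA
+\frac1\pi\int_{\D^*}\Bigl|\frac{g''}{g'}\Bigr|^2dA-4K(\phi).
$$
With $c$ the central charge of SLE$(\kappa)$, set
$$
\A(\phi):=\frac{\cc}{24}\,I(\phi)+2K(\phi),\qquad
\cc:=26-c=13+\frac{24}\kappa+\frac{3\kappa}2 .
$$

Our main result, Theorem~\ref{t.main}, is that for arbitrary homeomorphisms
$\phi_1,\phi_2$ the law of $\phi_1\circ\pp\circ\phi_2$ is equivalent to $\P$ if
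both belong to $\WP$, and singular to $\P$ otherwise. Theorem~\ref{t.wp} gives
$d\P^\phi/d\P$ for every $\phi\in\WP$, together with the identity
$$
H(\P^\phi\mid\P)=H(\P\mid\P^\phi)=\A(\phi)
$$
for the relative entropy. Thus a single value of $\kappa$ determines the
Weil--Petersson class and the functional $\A$, and no limit has to be taken.

The analogy between $\WP$ and the Cameron--Martin space comes from the work of
Wang~\cite{Wa}. The Loewner energy governs the large deviations of SLE as
$\kappa\to0$, and it was shown in~\cite{CW} to be the Onsager--Machlup
functional of the loop measure. Two papers are closest to ours. Baverez and
Jego~\cite{BJ} computed the density for analytic $\phi$, and we use their
formula as an input. Fan and Sung~\cite{FS} proved quasi-invariance under
Weil--Petersson homeomorphisms (with a further condition when a point of $\T$
is pinned), by describing $\pp$ through two Gaussian multiplicative chaos
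measures. The equivalence half of the dichotomy is therefore essentially
theirs. They also prove a converse for a single chaos measure. The welding
does not determine the two measures, so this gives no converse for SLE. What is
new here is the singularity half, the entropy identity, and the density for
nonanalytic $\phi$.

The proofs do not use Gaussian fields. They rest on a mean value property,
proved in Section~\ref{s.mean}: after the change of coordinate $\phi$, the
expected Riemann map of the loop is exactly $f_\phi$, and similarly for every
holomorphic function of the Riemann map. This gives the entropy identity in
Section~\ref{s.wp}. In Section~\ref{s.qs} we apply it to the Schwarzian
derivative to prove singularity for quasisymmetric $\phi\notin\WP$.
Section~\ref{s.rough} treats the remaining homeomorphisms by means of an
SLE$(\kappa;\rho)$ process, and Section~\ref{s.both} completes the proof.

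\section{A framework for boundary coordinate changes}\label{s.frame}

We use standard quasiconformal theory from~\cite{AIM,Le}. ``Dilatation'' means
complex dilatation. When we add or differentiate circle homeomorphisms, we
identify them with their lifts to $\R$.

The following facts can be found in~\cite{Cui,TT,Shen}. A homeomorphism $\phi$
is in $\WP$ if and only if it is absolutely continuous and
$\log\phi'\in H^{1/2}(\T)$. Give $\WP$ the topology of uniform convergence of
$\phi$ together with $H^{1/2}$ convergence of $\log\phi'$. Then $\WP$ is a
separable topological group, analytic diffeomorphisms are dense in it, and its
compact subsets are uniformly quasisymmetric. The function $\A$ is continuous,
is unchanged by composition with rotations, and satisfies $\A(\id)=0$ and
$\A(\phi^{-1})=\A(\phi)$.

We first describe the effect of a change of coordinate on the Riemann map.

\begin{definition}\label{d.action}
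Let $f\in\cS$ and let $\phi$ be quasisymmetric. Let $\Phi:\D\to\D$ be a
quasiconformal extension of $\phi^{-1}$, with dilatation $\mu$. Let $w$ be a
quasiconformal homeomorphism of $\C$ such that $w\circ f$ has dilatation $\mu$
in $\D$ and $w$ has dilatation $0$ off $f(\D)$. Then
$$
f\cdot\phi:=w\circ f\circ\Phi^{-1}
$$
is conformal. We normalize $w$ so that $f\cdot\phi\in\cS$.
\end{definition}

If $\psi=g^{-1}\circ f$ is a welding of $f$, then $w\circ g$ is conformal, and
so $\psi\circ\phi$ is a welding of $f\cdot\phi$. In particular
$\id\cdot\phi=f_\phi$. For $|\zeta|\le1$ put
$$
f^\zeta(z):=f(\zeta z)/\zeta,\qquad f^0:=\id .
$$
If $f$ is replaced by $f(r\,\cdot)$ in Definition~\ref{d.action}, then as
$r\nearrow1$ the dilatation of $w$ converges in measure on $f(\D)$, and it
vanishes elsewhere. Hence
\begin{equation}\label{e.radial}
f^r\cdot\phi\to f\cdot\phi\qquad\text{as }r\nearrow1.
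\end{equation}
The left side is determined by its quasisymmetric welding. Therefore
$f\cdot\phi$ does not depend on the choice of $\Phi$. It follows from the
definition that $(f\cdot\phi)\cdot\chi=f\cdot(\phi\circ\chi)$.

The SLE$(\kappa)$ loop is a.s.\ conformally removable, by~\cite{JS,RS} for
$\kappa<4$ and by~\cite{KMS} for $\kappa=4$. So there is a Borel set of full
$\P$-measure, each element $\psi$ of which is a welding of exactly one
$f_\psi\in\cS$, and $\psi\mapsto f_\psi$ is Borel. Whenever $\pp\circ\phi$ lies
in this set, $f_{\pp\circ\phi}=\ff\cdot\phi$. This has two consequences for
quasisymmetric $\phi$. If $\P^\phi\ll\P$, then $f_\psi$ under $\P^\phi$ has the
law of $\ff\cdot\phi$. If the laws of $\ff\cdot\phi$ and $\ff$ are singular,
then so are $\P^\phi$ and $\P$.

We now recall the analytic case. Let $Sf$ be the Schwarzian derivative of $f$,
and define $q_n(f)$ by
$$
\frac{\cc}{12}\,z^2Sf(z)+\Bigl(\frac{zf'(z)}{f(z)}\Bigr)^2
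=1+\sum_{n\ge1}q_n(f)\,z^n .
$$
For a real valued analytic function $v(\theta)=\sum_n\hat v_ne^{in\theta}$ set
$$
\Theta_v(f):=2\,\Im\sum_{n\ge1}q_n(f)\,\overline{\hat v_n}.
$$
The series converges uniformly on $\cS$. The first variation formulas for $K$
and $I$ (see~\cite{KY,TT,SuW}) say that the derivative of
$t\mapsto\A(\psi\circ(\id+tv))$ at $t=0$ is $\Theta_v(f_\psi)$. Given an
analytic diffeomorphism $\chi$, let $\chi_t=(1-t)\,\id+t\chi$ and
$v_t=\partial_t\chi_t/\chi_t'$, and put
\begin{equation}\label{e.Delta}
\Delta_\chi(f):=\int_0^1\Theta_{v_t}(f\cdot\chi_t)\,dt .
\end{equation}
The maps $\chi_t^{-1}$ have smooth extensions which are conformal near $\T$.
Using these, we see that $f\cdot\chi_t$ is continuous in $(t,f)$. Thus
$\Delta_\chi$ is the continuous function on $\cS$ which satisfies
\begin{equation}\label{e.diff}
\Delta_\chi(f_\psi)=\A(\psi\circ\chi)-\A(\psi),\qquad\psi\in\WP .
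\end{equation}
In this notation the formula of Baverez and Jego reads as follows.

\begin{theorem}[\cite{BJ}]\label{t.bj}
For every analytic diffeomorphism $\chi$ of $\T$,
$$
d\P^{\chi^{-1}}(\psi)=\exp\bigl(-\Delta_\chi(f_\psi)\bigr)\,d\P(\psi).
$$
\end{theorem}

When $\chi$ is a M\"obius transformation with $\chi(0)=a$, the density is
$|f_\psi'(a)|^2(1-|a|^2)^2$.

Finally, the loop measure is invariant under rotations and under
$z\mapsto1/\bar z$. Hence $\ff^\zeta$ has the law of $\ff$ when $|\zeta|=1$,
and $\P$ is invariant under composition with rotations on either side and
under $\psi\mapsto\psi^{-1}$.

\section{A mean value property}\label{s.mean}

A continuous function $F:\cS\to\C$ will be called \emph{holomorphic} if
$F(h_\zeta)$ is holomorphic in $\zeta$ whenever $h_\zeta\in\cS$ and
$h_\zeta(z)$ is holomorphic in $\zeta$ for each $z$. Examples are $q_n(f)$ and
$Sf(z)$, and uniform limits of their linear combinations.

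\begin{lemma}\label{l.holo}
Let $F$ be holomorphic, $f\in\cS$, and $\phi$ quasisymmetric. Then
$\zeta\mapsto F(f^\zeta\cdot\phi)$ is a bounded holomorphic function in $\D$,
whose radial limit at $e^{i\theta}$ is $F(f^{e^{i\theta}}\cdot\phi)$.
\end{lemma}

\begin{proof}
The radial limits are given by~\eqref{e.radial}. The rest is the classical fact
that right translations of the universal Teichm\"uller curve are holomorphic.
We recall the argument. Fix $\zeta_0\in\D$. Extend $f^{\zeta_0}$ from a
neighborhood of $\overline\D$ to a diffeomorphism $h$ of $\C$ which is affine
near $\infty$. Let $h_\zeta=h+\beta\,(f^\zeta-f^{\zeta_0})$, where $\beta$ is a
smooth cutoff equal to $1$ on $\overline\D$. For $\zeta$ near $\zeta_0$, this is
a quasiconformal extension of $f^\zeta$ whose dilatation is holomorphic in
$\zeta$.

Let $\Psi$ be a quasiconformal extension of $\phi$ to $\D^*$ fixing $\infty$,
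and let $w$ be as in Definition~\ref{d.action} for $f^\zeta$. Then
$w\circ h_\zeta\circ\Psi$ extends $f^\zeta\cdot\phi$ quasiconformally to $\D^*$
and fixes $\infty$. Its dilatation is that of $h_\zeta\circ\Psi$, which is
holomorphic in $\zeta$ by the composition formula. The Ahlfors--Bers theorem
shows that $(f^\zeta\cdot\phi)(z)$ is holomorphic in $\zeta$.
\end{proof}

\begin{corollary}\label{c.mean}
If $F$ is holomorphic and $\phi$ is quasisymmetric, then
$$
\E\,F(\ff\cdot\phi)=F(f_\phi),\qquad
\E\log|F(\ff\cdot\phi)|\ge\log|F(f_\phi)| .
$$
Also $\E\,\Delta_\chi(\ff\cdot\phi)=\Delta_\chi(f_\phi)$ for every analytic
diffeomorphism $\chi$.
\end{corollary}

\begin{proof}
The function in Lemma~\ref{l.holo} takes the value $F(f_\phi)$ at $\zeta=0$,
whatever $f$ is. Apply the mean value theorem and Jensen's inequality for
bounded holomorphic functions, and use that $\ff^{e^{i\theta}}$ has the law of
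$\ff$. The last claim follows from~\eqref{e.Delta} and the first claim for
$\phi\circ\chi_t$, since $\Theta_v$ is the imaginary part of a holomorphic
function.
\end{proof}

Next we bound the fluctuations of the Schwarzian derivative. Write
$$
\sigma_f(z):=(1-|z|^2)^2\,Sf(z),
$$
and recall that $|\sigma_f|\le6$ for all univalent $f$.

\begin{lemma}\label{l.var}
Let $(X,m)$ be a measure space, and let $z$ be a measurable map from $X$ to a
compact subset of $\D$. Suppose that $m(z^{-1}(B))\le L$ for every hyperbolic
disk $B$ of radius $1$. Then for $b\in L^2(m)$,
$$
\E\,\Bigl|\int b(x)\,\sigma_\ff(z(x))\,dm(x)\Bigr|^2\le C\,L\int|b|^2\,dm,
$$
where $C$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{e.qn}
\E|q_n(\ff)|^2=\omega_n:=\frac{\cc}{12}(n^3-n)+2n .
\end{equation}
Let $v(\theta)=2\cos n\theta$ and $\chi=\id+tv$. Differentiating the welding
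equation $f=g\circ\chi^{-1}$ at $t=0$ gives
$\dot f-\dot g=-i(z^{n+1}+z^{1-n})$. Hence
$f_{\chi^{-1}}(z)=z-it\,z^{n+1}+o(t)$, and
$q_n(f_{\chi^{-1}})=-it\,\omega_n+o(t)$. Theorem~\ref{t.bj} and
Corollary~\ref{c.mean} give
$$
\E\bigl[q_n(\ff)\,e^{-\Delta_\chi(\ff)}\bigr]
=\E\,q_n(\ff\cdot\chi^{-1})=-it\,\omega_n+o(t).
$$
Now $\Delta_\chi=2t\,\Im q_n+o(t)$ uniformly on $\cS$, and
$\E\,q_n(\ff)=\E\,q_n(\ff)^2=0$ by rotation invariance. So the left side is
$-it\,\E|q_n(\ff)|^2+o(t)$, which proves~\eqref{e.qn}.

Write $z^2S\ff(z)=\sum_{n\ge2}s_nz^n$ and $(z\ff'/\ff)^2=\sum_n p_nz^n$. On the
annulus $U=\{1-\frac1{2n}<|z|<1-\frac1{4n}\}$ we have
$C^{-1}\le|\ff|\le Cn^2$. Averaging Cauchy's formula over the circles in $U$,
$$
|p_n|\le Cn\int_U|\ff'/\ff|^2\,dA=Cn\int_{\ff(U)}|w|^{-2}\,dA(w)
\le Cn\log(2n).
$$
Since $\frac{\cc}{12}s_n=q_n-p_n$, we get $\E|s_n|^2\le Cn^3$. By rotation
invariance the $s_n$ are orthogonal.

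Consider the Hilbert space of holomorphic functions on $\D$ with norm
$\|h\|^2=\int(1-|z|^2)^4|h|^2\,d\lambda$. The monomials $e_n(z)=z^{n-2}$,
$n\ge2$, are orthogonal, and $\|e_n\|^2=2\pi/(n^3-n)$. Let
$\Lambda(h)=\int b\,(1-|z|^2)^2h(z)\,dm$. The expectation to be estimated is
$$
\sum_{n\ge2}\E|s_n|^2\,|\Lambda(e_n)|^2\le C\,\|\Lambda\|^2 .
$$
By subharmonicity, the value of $(1-|z|^2)^4|h(z)|^2$ at a point is at most a
constant times its $\lambda$-integral over the hyperbolic unit disk about that
point. Hence $\int(1-|z|^2)^4|h(z)|^2\,dm\le CL\|h\|^2$, and the
Cauchy--Schwarz inequality gives $\|\Lambda\|^2\le CL\int|b|^2dm$.
\end{proof}

\begin{remark}
The number $\omega_n$ is the squared norm of $L_{-n}$ applied to a unit Virasoro
highest weight vector of weight $1$ and central charge $\cc$. So~\eqref{e.qn}
is what one expects of a unitarizing measure in the sense of Airault and
Malliavin~\cite{AM}. For $\kappa=8/3$, moments of this kind were studied
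in~\cite{CP}.
\end{remark}

\section{Weil--Petersson coordinate changes}\label{s.wp}

Formally, $\P$ has density $e^{-\A}$ with respect to a Haar measure. Since
$\pp$ has infinite energy, we regularize using equipotentials. For $|\zeta|<1$
let $\pp^\zeta$ be a welding of $\ff^\zeta$. This is an analytic
diffeomorphism.

\begin{theorem}\label{t.wp}
Let $\kappa\in(0,4]$ and $\phi\in\WP$. Then $\P^\phi$ and $\P$ are equivalent,
$$
H(\P^\phi\mid\P)=H(\P\mid\P^\phi)=\frac{\cc}{24}\,I(\phi)+2K(\phi),
$$
and almost surely
$$
\frac{d\P^\phi}{d\P}(\pp)
=\lim_{r\nearrow1}\exp\bigl(\A(\pp^r)-\A(\pp^r\circ\phi^{-1})\bigr).
$$
\end{theorem}

\begin{proof}
Take analytic diffeomorphisms $\chi_n\to\phi$ in $\WP$, and set
$\ell_n=-\Delta_{\chi_n^{-1}}$. By Theorem~\ref{t.bj}, $\ell_n(f_\psi)$ is the
logarithm of $d\P^{\chi_n}/d\P$. For every $\chi\in\WP$,
Corollary~\ref{c.mean} and~\eqref{e.diff} give
\begin{equation}\label{e.cross}
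\E\,\ell_n(\ff\cdot\chi)=\A(\chi)-\A(\chi\circ\chi_n^{-1}).
\end{equation}
With $\chi=\chi_n$, this says that $H(\P^{\chi_n}\mid\P)=\A(\chi_n)$. Since
$\P^{\chi_n}\to\P^\phi$ weakly and entropy is lower semicontinuous,
$H(\P^\phi\mid\P)\le\A(\phi)$. In particular $\P^\phi\ll\P$. In the other
direction, the variational inequality for entropy and~\eqref{e.cross} give
$$
H(\P^\phi\mid\P)\ge\E\,\ell_n(\ff\cdot\phi)-\log\E\,e^{\ell_n(\ff)}
=\A(\phi)-\A(\phi\circ\chi_n^{-1})\longrightarrow\A(\phi).
$$
So $H(\P^\phi\mid\P)=\A(\phi)$. Composition on the right is a measurable
bijection, and therefore
$H(\P^\phi\mid\P^\chi)=\A(\phi\circ\chi^{-1})$ for all $\phi,\chi\in\WP$. This
gives the second entropy, and hence the equivalence.

In particular $H(\P^\phi\mid\P^{\chi_n})\to0$. By Pinsker's inequality,
$e^{\ell_n(\ff)}$ converges in $L^1$ to $d\P^\phi/d\P$, which we write as
$e^{\ell(\ff)}$. Thus $\ell_n(\ff)\to\ell(\ff)$ in probability, and the positive
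parts converge in $L^1$. Also
$\E\,\ell_n(\ff)=-\A(\chi_n)\to-\A(\phi)=\E\,\ell(\ff)$. Scheff\'e's lemma,
applied to the negative parts, shows that $\ell_n(\ff)\to\ell(\ff)$ in $L^1$.

By rotation invariance, along a subsequence we have a.s.\
$\ell_n(\ff^{e^{i\theta}})\to\ell(\ff^{e^{i\theta}})$ in $L^1(d\theta)$. By
Lemma~\ref{l.holo} and~\eqref{e.Delta}, the Poisson integral of
$\ell_n(\ff^{e^{i\theta}})$ is
$$
\ell_n(\ff^\zeta)=\A(\pp^\zeta)-\A(\pp^\zeta\circ\chi_n^{-1}).
$$
Letting $n\to\infty$, we find that
$\A(\pp^\zeta)-\A(\pp^\zeta\circ\phi^{-1})$ is a.s.\ the Poisson integral of
$\ell(\ff^{e^{i\theta}})$. Fatou's theorem gives convergence along almost every
radius. By rotation invariance, convergence along the radius $[0,1)$ then holds
almost surely.
\end{proof}

\begin{remark}
In finite dimensions, the analogous fact is that the relative entropy of two
coherent state densities on a bounded symmetric domain is a multiple of
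Calabi's diastasis. Here $\A$ is a K\"ahler potential for a right invariant
metric~\cite{KY,TT}, and $\A(\phi\circ\chi^{-1})$ plays the role of the
diastasis.
\end{remark}

\section{Other quasisymmetric coordinate changes}\label{s.qs}

To prove singularity one usually finds a statistic which is concentrated at
different values under the two laws. For holomorphic statistics, concentration
under one of the laws is enough.

\begin{lemma}\label{l.sing}
Let $\phi$ be quasisymmetric. Suppose that $F_n$ are holomorphic functions on
$\cS$ such that $F_n(f_\phi)=1$, $\sup_n\E|F_n(\ff\cdot\phi)|<\infty$, and
$F_n(\ff)\to0$ in probability. Then $\P^\phi\perp\P$.
\end{lemma}

\begin{proof}
By Corollary~\ref{c.mean},
$\E\log^-|F_n(\ff\cdot\phi)|\le\E\log^+|F_n(\ff\cdot\phi)|\le C$. Hence the
event $|F_n(\ff\cdot\phi)|\le\eps$ has probability at most $C/\log(1/\eps)$,
for all $n$ and all $\eps<1$. The probability that $|F_n(\ff)|\le\eps$ tends to
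$1$. So the laws of $\ff\cdot\phi$ and $\ff$ are singular.
\end{proof}

The work lies in bounding $\E|F_n(\ff\cdot\phi)|$. For this we need to compare
the Schwarzians of $f\cdot\phi$ and $f$, uniformly over $f\in\cS$. In the next
two lemmas, constants depend only on a bound $k<1$ for the moduli of the
dilatations, and $B_r=\{|z|<r\}$.

\begin{lemma}\label{l.mob}
There is a $\delta>0$ with the following property. Let $w$ be a quasiconformal
homeomorphism of the sphere whose dilatation $\nu$ satisfies $|\nu|\le k$ and
$$
\eps^2:=\int_\C|\nu|^2(1+|z|)^{-4}\,dA\le\delta^2 .
$$
Then there is a M\"obius transformation $M$ such that $\hat w=M\circ w$
satisfies $|\hat w-\id|\le1/20$ on $B_2$ and
$\|\hat w-\id\|_{L^2(B_2)}\le C\eps$.
\end{lemma}

\begin{proof}
Let $w_1(z)=z+O(1/z)$ be the principal solution with dilatation
$\nu\,1_{B_{12}}$. Then $w_1-\id$ is the Cauchy transform of $\bar\partial w_1$,
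which is supported in $\overline{B_{12}}$. The Neumann series gives
$$
\|\bar\partial w_1\|_2=\|\partial w_1-1\|_2\le C\eps,\qquad
\|\bar\partial w_1\|_p\le C\eps^{2/p}\quad\text{for some }p=p(k)>2 .
$$
Hence $\|w_1-\id\|_{L^2(B_2)}\le C\eps$ and
$\|w_1-\id\|_\infty\le C\eps^{2/p}$. If $\delta$ is small, the dilatation
$\nu_2$ of $w\circ w_1^{-1}$ therefore vanishes on $B_6$, and
\begin{align*}
\int|\nu_2|^2|z|^{-4}\,dA
&=\int_{|z|>12}|\nu|^2\,|\partial w_1|^2\,|w_1|^{-4}\,dA\\
&\le C\int_{|z|>12}\bigl(|\nu|^2+|\partial w_1-1|^2\bigr)|z|^{-4}\,dA
\le C\eps^2 .
\end{align*}
In the coordinate $1/z$, the dilatation $\nu_2$ is supported in
$\overline{B_{1/6}}$ and has $L^2$ norm at most $C\eps$. The corresponding
principal solution $W$ satisfies $|W-\id|\le C\eps$ outside $B_{1/3}$. So
$w_2(z)=1/W(1/z)$ has dilatation $\nu_2$, and $|w_2-\id|\le C\eps$ on $B_3$. The
map $\hat w=w_2\circ w_1$ has dilatation $\nu$ and satisfies both estimates.
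\end{proof}

For $f\in\cS$ and $a,b\in\D$, let $d_f(a)=(1-|a|^2)|f'(a)|$ and
$$
G_f(a,b):=\frac{d_f(a)^2\,d_f(b)^2}{\bigl(d_f(a)+d_f(b)+|f(a)-f(b)|\bigr)^4}.
$$
This kernel is symmetric. It is unchanged if $f$ is followed by an affine map,
and $G_{f\circ M}(a,b)=G_f(Ma,Mb)$ for automorphisms $M$ of $\D$. Reducing to
$a=0$ and changing variables by $f$, we get
\begin{equation}\label{e.schur}
\int_\D G_f(a,b)\,d\lambda(b)\le\int_\C(1+|z|)^{-4}\,dA<\infty .
\end{equation}
By the Koebe distortion theorem, $G_f(a,b)$ changes by at most a bounded factor
when $b$ moves a bounded hyperbolic distance.

\begin{lemma}\label{l.stab}
Let $\phi$, $\Phi$ and $\mu$ be as in Definition~\ref{d.action}, with
$|\mu|\le k$. There are a measurable function $u$ on $\D$ with $|u|\le C$, and a
measurable map $a\mapsto a^*$ which moves points a hyperbolic distance at most
$1$, such that for all $f\in\cS$ and $a\in\D$,
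$$
\bigl|\sigma_{f\cdot\phi}(\Phi(a))-u(a)\,\sigma_f(a^*)\bigr|^2
\le C\int_\D\bigl(G_f+G_\id\bigr)(a,b)\,|\mu(b)|^2\,d\lambda(b).
$$
\end{lemma}

It is important that $u$ and $a^*$ do not depend on $f$.

\begin{proof}
Compose with automorphisms of $\D$ to arrange that $a=\Phi(a)=0$. This
multiplies the values of $\sigma$ by unimodular factors which do not depend on
$f$. Renormalize $f$ by an affine map so that $f\in\cS$. Extend $\Phi$ to the
sphere by reflection. Let $\eps_0$ and $\eps_1$ be the quantities $\eps$ of
Lemma~\ref{l.mob} for $\Phi$ and for the map $w$ of Definition~\ref{d.action}.
The Koebe $1/4$ theorem gives $d_f(b)\le4(1+|f(b)|)$, and so
$$
\eps_1^2=\int_\D\frac{|\mu(b)|^2\,d_f(b)^2}{(1+|f(b)|)^4}\,d\lambda(b)
\le C\int_\D G_f(0,b)\,|\mu(b)|^2\,d\lambda(b).
$$
Also $\eps_0^2\le C\int(1-|b|^2)^2|\mu(b)|^2\,d\lambda(b)$. In the original
coordinates this last kernel is $(1-|a|^2)^2(1-|b|^2)^2|1-\bar ab|^{-4}$, which
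is comparable to $G_\id(a,b)$. It therefore suffices to prove that
\begin{equation}\label{e.goal}
|S(f\cdot\phi)(0)-u\,\sigma_f(a^*)|\le C(\eps_0+\eps_1).
\end{equation}

If $\eps_0>\delta$, take $u=0$ and $a^*=0$, and use $|\sigma|\le6$. Otherwise,
let $\hat\Phi=M\circ\Phi$ be given by Lemma~\ref{l.mob}, and put
$$
a^*=M(0)=\hat\Phi(0),\qquad u=M'(0)^2\,(1-|a^*|^2)^{-2}.
$$
Then $|a^*|\le1/20$. The set $\Phi(B_{1/2})$ contains a disk about $0$ of radius
depending only on $k$, and $M$ maps it into $\D$. So $|u|\le C$. The
construction in Lemma~\ref{l.mob} involves no choices, and gives measurable
dependence on the original point $a$.

Since the left side of~\eqref{e.goal} is bounded, we may assume that
$\eps_0+\eps_1$ is small. Let $\hat w=N\circ w$ be given by Lemma~\ref{l.mob},
and consider
$$
h:=N\circ(f\cdot\phi)\circ M^{-1}=\hat w\circ f\circ\hat\Phi^{-1}.
$$
As $f(B_{1/2})\subset B_2$, the function $h$ is holomorphic and bounded by $3$
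on $\hat\Phi(B_{1/2})\supset B_{2/5}$. So it is Lipschitz on $B_{3/10}$, and on
$B_{1/4}$ we have
$$
|h-f|\le|h-h\circ\hat\Phi|+|\hat w\circ f-f|
\le C\,|\hat\Phi-\id|+|\hat w-\id|\circ f .
$$
On $B_{1/4}$ the derivative $f'$ is bounded above and below, uniformly in
$f\in\cS$. Thus $\|h-f\|_{L^2(B_{1/4})}\le C(\eps_0+\eps_1)$, and Cauchy's
estimates give $|Sh-Sf|\le C(\eps_0+\eps_1)$ on $B_{1/8}$. Finally,
$S(f\cdot\phi)(0)=M'(0)^2\,Sh(a^*)$, and~\eqref{e.goal} follows.
\end{proof}

\begin{theorem}\label{t.qs}
If $\phi$ is quasisymmetric and $\phi\notin\WP$, then $\P^\phi\perp\P$.
\end{theorem}

\begin{proof}
Constants may now depend on $\phi$ and $\kappa$. Suppose first that
$\sigma_{f_\phi}(z)$ does not tend to $0$ as $|z|\to1$. Choose points
$z_1,z_2,\dots$ at mutual hyperbolic distance at least $1$, with
$\inf_j|\sigma_{f_\phi}(z_j)|>0$, and let
$$
F_n(f)=\frac1n\sum_{j=1}^n\frac{\sigma_f(z_j)}{\sigma_{f_\phi}(z_j)} .
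$$
These functions are uniformly bounded on $\cS$, and $F_n(f_\phi)=1$.
Lemma~\ref{l.var} gives $\E|F_n(\ff)|^2\le C/n$. So Lemma~\ref{l.sing} applies.

Now suppose that $\sigma_{f_\phi}(z)\to0$ as $|z|\to1$. We first reduce to the
case $\|\sigma_{f_\phi}\|_\infty<2$. Let $\chi_r$ be a welding of $(f_\phi)^r$,
which is an analytic diffeomorphism. Our assumption implies that
$\sigma_{(f_\phi)^r}\to\sigma_{f_\phi}$ uniformly as $r\nearrow1$. The Bers
embedding is a homeomorphism onto its image, so the Teichm\"uller distance from
$\chi_r$ to $\phi$ tends to $0$. This distance is right invariant. Hence
$\tilde\phi=\phi\circ\chi_r^{-1}$ satisfies
$\|\sigma_{f_{\tilde\phi}}\|_\infty<2$ for some $r$, and
$\tilde\phi\notin\WP$. If $\P^{\tilde\phi}\perp\P$, then
$\P^\phi\perp\P^{\chi_r}$, and $\P^{\chi_r}$ is equivalent to $\P$. We may
therefore replace $\phi$ by $\tilde\phi$.

By the Ahlfors--Weill theorem, $f_\phi$ then has a quasiconformal extension to
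the sphere whose dilatation at $1/\bar z$ has modulus
$\frac12|\sigma_{f_\phi}(z)|$. Write $\phi=g^{-1}\circ f_\phi$. Follow the
extension by $g^{-1}$ and conjugate by reflection in $\T$. The result is a
quasiconformal extension of $\phi$ to $\D$. Let $\Phi$ be its inverse, and let
$\mu$ be the dilatation of $\Phi$. Then
$$
\beta(a):=\sigma_{f_\phi}(\Phi(a))\quad\text{satisfies}\quad|\beta|=2|\mu| .
$$
Since $\phi^{-1}\notin\WP$, we have $\int|\beta|^2\,d\lambda=\infty$.

For $j\ge0$ let $U_j=\{1-2^{-j}\le|a|<1-2^{-j-1}\}$, and let
$D_n=U_0\cup\dots\cup U_n$. Both $\lambda(U_n)$ and $\lambda(D_n)$ are
comparable to $2^n$. Put
$$
N_n:=\int_{D_n}|\beta|^2\,d\lambda,\qquad
F_n(f):=\frac1{N_n}\int_{D_n}\overline{\beta(a)}\,\sigma_f(\Phi(a))\,d\lambda(a).
$$
Then $N_n\to\infty$ and $F_n(f_\phi)=1$. The preimage under $\Phi$ of a
hyperbolic unit disk has bounded hyperbolic diameter. So Lemma~\ref{l.var}
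gives $\E|F_n(\ff)|^2\le C/N_n\to0$.

It remains to bound $\E|F_n(\ff\cdot\phi)|$ along a subsequence. With $u$ and
$a^*$ as in Lemma~\ref{l.stab}, write
$$
F_n(\ff\cdot\phi)
=\frac1{N_n}\int_{D_n}\overline{\beta(a)}\,u(a)\,\sigma_\ff(a^*)\,d\lambda(a)+R_n .
$$
Since $u$ and $a^*$ are deterministic, Lemma~\ref{l.var} bounds the second
moment of the first term by $C/N_n$. By Cauchy--Schwarz and Lemma~\ref{l.stab},
$$
\E|R_n|^2\le\frac C{N_n}\int_\D\Gamma_n\,|\beta|^2\,d\lambda,\qquad
\Gamma_n(b):=\int_{D_n}\E\bigl[G_\ff(a,b)+G_\id(a,b)\bigr]\,d\lambda(a).
$$
From~\eqref{e.schur} and the symmetry of the kernels, $\Gamma_n\le C$ and
$\int\Gamma_n\,d\lambda\le C\,2^n$. By rotation invariance of the law of $\ff$,
the function $\Gamma_n$ is radial. By the Koebe estimate
after~\eqref{e.schur}, its values on any one $U_j$ are therefore within a
bounded factor of each other. Let $m_j$ be the $\lambda$-average of $|\beta|^2$
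on $U_j$. Integrating separately over $D_n$ and its complement, we get
$$
\int_\D\Gamma_n\,|\beta|^2\,d\lambda\le C\,N_n+C\,2^n\sup_{j>n}m_j .
$$
The sequence $m_j$ is bounded, so there are infinitely many $n$ with
$\sup_{j>n}m_j\le2m_n$. Since $2^nm_n\le CN_n$, we have $\E|R_n|^2\le C$ for
these $n$. Lemma~\ref{l.sing} completes the proof.
\end{proof}

\begin{remark}
The singularity of the laws of $\ff\cdot\phi$ and $\ff$ was deduced from three
properties only: rotation invariance, the bound $\E|s_n|^2\le Cn^3$, and
quasi-invariance under analytic diffeomorphisms. It holds for any random
element of $\cS$ with these properties.
\end{remark}

\section{Coordinate changes that are not quasisymmetric}\label{s.rough}

If $\phi$ is not quasisymmetric, Definition~\ref{d.action} is unavailable, and
we work with the welding itself. Write $|J|$ for the length of an interval $J$.

\begin{lemma}\label{l.tight}
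The laws of $|\pp[t,2t]|\big/|\pp[0,t]|$, $0<t<1$, form a tight family of
measures on $(0,\infty)$.
\end{lemma}

\begin{proof}
For a continuous strictly monotone function $h$ and $L\ge1$, let
$$
Q_L(h,x,t):=|h(J)|\big/\min_{J'}|h(J')|,\qquad J=[x-Lt,x+Lt],
$$
where $J'$ ranges over the subintervals of $J$ of length $t/L$. By rotation
invariance, it suffices to show that $Q_1(\pp,x,t)$ is bounded in probability
as $t\to0$, when $x$ is uniform and independent of $\pp$. We first prove the
analogous statement for chordal SLE.

Consider the centered backward Loewner flow
$$
dZ_s(z)=-\frac{2\,ds}{Z_s(z)}-\sqrt\kappa\,dB_s,\qquad Z_0(z)=z .
$$
For real $x\ne0$, let $\psi_0(x)$ be the point of the opposite sign which is
absorbed at $0$ at the same time as $x$. For fixed $s$, the map $Z_s$ has the
law of the inverse of the centered forward SLE$(\kappa)$ map at time $s$. So
the restriction of $\psi_0$ to the points absorbed by time $s$ has the law of
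the map which identifies the two sides of the forward curve. Also $\psi_0$
exchanges the two half-lines homeomorphically; see~\cite{RS,RZ}. We claim that
for fixed $x\ne0$ and $L$,
\begin{equation}\label{e.chordal}
Q_L(\psi_0,x,t)\text{ is bounded in probability as }t\to0 .
\end{equation}
By scaling and symmetry we may take $J=[1-2Lt,1]$.

Let $\tau_n$ be the first time that $Z_s(1)=e^{-n}$, and let
$Y_n=e^nZ_{\tau_n}$. By scaling and the strong Markov property,
$Y_n=y_n\circ\dots\circ y_1$, where the $y_j$ are i.i.d.\ conformal maps from the
upper half plane $\HH$ onto $\HH$ minus a slit, each fixing $1$. Extend them to
an i.i.d.\ sequence $\mathbf y=(y_j)_{j\in\Z}$, and let $\vartheta$ be the
shift. Put $\xi_j=\log y_j'(1)$. Then
$$
\xi_1=1+2\int_0^{\tau_1}Z_s(1)^{-2}\,ds\ge1 .
$$
In the clock $\int Z_s(1)^{-2}ds$, the process $\log Z_s(1)$ is a Brownian
motion with drift $-(2+\kappa/2)$. So $\E\,\xi_1<\infty$. On the points of
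$(0,1]$ not yet absorbed at time $\tau_n$,
\begin{equation}\label{e.conj}
\psi_0=Y_n^{-1}\circ\psi_n\circ Y_n,
\end{equation}
where $\psi_n$ is obtained from $\vartheta^n\mathbf y$ in the same way that
$\psi_0|_{(0,1]}$ is obtained from $\mathbf y$.

We next bound the distortion of $Y_n^{-1}$. The slits of
$y_0\circ\dots\circ y_{-n}$ increase with $n$. Let $\eta(\mathbf y)$ be their
union. We identify it by time reversal, as in~\cite[\S3]{DMS}. The process
$Z_s(1)/\sqrt\kappa$ is a Bessel process of dimension $1-4/\kappa$. By Williams'
theorem~\cite{RY}, its reversal from the absorption time is a Bessel process of
dimension $3+4/\kappa$ started at $0$ and stopped at a last passage time. The
latter is the Bessel process that drives forward SLE$(\kappa;\rho)$ with
$\rho=\kappa$ and force point $0^+$. Run this SLE up to the last time at which
the force point is at distance $1$ from the driving function. Then
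$\eta(\mathbf y)$ has the law of the image of the rest of the curve under the
centered Loewner map. An SLE$(\kappa;\kappa)$ with $\kappa\le4$ is a simple
curve which tends to $\infty$ and meets $\R$ only at $0$~\cite{LSW,MS}.
Consequently, $\eta(\mathbf y)$ is a.s.\ at positive distance from every compact
subset of $\R\setminus\{0\}$.

By reflection, $Y_n^{-1}$ is univalent off $\eta(\vartheta^n\mathbf y)$ and its
mirror image. The Koebe distortion theorem now provides an a.s.\ finite
function $V(\mathbf y)$ with the following property. For every $n\ge0$, the
derivative of $Y_n^{-1}$ varies by a factor of at most
$V(\vartheta^n\mathbf y)$ on each of the intervals $[\frac12,1]$ and
$\psi_n[\frac12,1]$.

Let $\eps>t$, and let $n$ be the largest integer with
$\xi_1+\dots+\xi_n\le T:=\log(\eps/t)$. For any event $\mathcal B$, we sum over
the values of $n$ and use stationarity and $\xi_j\ge1$ to obtain
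\begin{align*}
\Pr[\vartheta^n\mathbf y\in\mathcal B]
&=\E\Bigl[1_{\mathcal B}(\mathbf y)\;
\#\bigl\{j\ge0:T-\xi_1<\xi_0+\dots+\xi_{1-j}\le T\bigr\}\Bigr]\\
&\le\E\bigl[1_{\mathcal B}(\mathbf y)\,(1+\xi_1)\bigr].
\end{align*}
So every a.s.\ finite function of $\mathbf y$, when evaluated at
$\vartheta^n\mathbf y$, is bounded in probability uniformly in $t$ and $\eps$.
Write $V=V(\vartheta^n\mathbf y)$, and fix $\eps$ so small that $4L\eps V\le1$
with probability close to $1$. We have
$\eps e^{-\xi_{n+1}}<tY_n'(1)\le\eps$. When $4L\eps V\le1$, the map $Y_n$
therefore takes $J$ into $[\frac12,1]$, and takes each $J'$ to an interval of
length at least $\eps e^{-\xi_{n+1}}/(LV)$. By~\eqref{e.conj}, $Q_L$ is then at
most $V\,|\psi_n[\frac12,1]|$ divided by the least length of the image under
$\psi_n$ of such an interval. For fixed $\eps$ this bound is an a.s.\ finite
function of $\vartheta^n\mathbf y$. This proves~\eqref{e.chordal}.

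We return to the loop. By~\cite{Zh}, the loop measure with a root chosen from
the Minkowski content of the loop is the integral over the plane of the rooted
loop measures. Under a rooted measure, given the arc from the root to the first
point at distance $1/j$ from it, the rest of the loop is a chordal
SLE$(\kappa)$ in the complement of that arc. So dilate our loop by an
independent factor which has a density, and choose a root from its normalized
Minkowski content. On the event that the $j$th arc exists, map its complement
conformally to $\HH$. The rest of the loop becomes a curve $\eta_j$ whose law
is absolutely continuous with respect to chordal SLE$(\kappa)$.

Almost surely the point of the loop with coordinate $x$ is not the root. It
therefore corresponds to a point of $\eta_j(0,s)$ for some integers $j$ and
$s$. Let $\psi_{j,s}$ be the map identifying the two sides of $\eta_j[0,s]$. By
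Schwarz reflection, $\pp=\alpha_2\circ\psi_{j,s}\circ\alpha_1$ near $x$, where
$\alpha_1$ and $\alpha_2$ are analytic diffeomorphisms between intervals which
do not depend on $x$. If $2/L<|\alpha_1'(x)|<L/2$, then
$$
Q_1(\pp,x,t)\le2\,Q_L\bigl(\psi_{j,s},\alpha_1(x),t\bigr)
\qquad\text{for all small }t .
$$
The law of $(\eta_j,\alpha_1(x))$ is absolutely continuous with respect to the
product of chordal SLE$(\kappa)$ and Lebesgue measure. So the right side is
bounded in probability, by~\eqref{e.chordal}. Countably many choices of
$(j,s,L)$ cover an event of full probability, and the lemma follows.
\end{proof}

\begin{theorem}\label{t.rough}
If $\phi$ is a homeomorphism of $\T$ which is not quasisymmetric, then
$\P^\phi\perp\P$.
\end{theorem}

\begin{proof}
By the Beurling--Ahlfors theorem, there are adjacent arcs $J_n,J_n'$ of equal
length with $|\phi(J_n')|/|\phi(J_n)|\to\infty$. Their lengths necessarily tend
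to $0$. Under $\P$, the ratio $|\psi(J_n')|/|\psi(J_n)|$ is bounded in
probability, by Lemma~\ref{l.tight}. It suffices to show that under $\P^\phi$ it
tends to $\infty$ in probability.

By rotation invariance we may assume that $\phi(J_n)=[-t,0]$ and
$\phi(J_n')\supset[0,2^jt]$, where $j\to\infty$ with $n$. (The case where the
arcs come in the other order is identical.) We have
$$
\frac{|\pp[0,2^jt]|}{|\pp[0,t]|}=\prod_{i=0}^{j-1}(1+X_i),\qquad
X_i:=\frac{|\pp[2^it,2^{i+1}t]|}{|\pp[0,2^it]|}.
$$
Given $\eps>0$, Lemma~\ref{l.tight} provides $\delta>0$ with
$\P[X_i<\delta]\le\eps$ for all $i$. With probability at least $1-2\eps$, half
of the $X_i$ are at least $\delta$, and the product is at least
$(1+\delta)^{j/2}$. Since $|\pp[-t,0]|/|\pp[0,t]|$ is bounded in probability,
the result follows.
\end{proof}

\section{Changing both coordinates}\label{s.both}

It remains to show that a change of coordinate on one side of the loop cannot
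compensate for a change on the other. Let $R_\theta$ denote rotation by
$\theta$.

\begin{lemma}\label{l.conj}
If $\chi$ is a homeomorphism of $\T$ and
$\chi_\theta:=\chi\circ R_\theta\circ\chi^{-1}\in\WP$ for every $\theta$, then
$\chi\in\WP$.
\end{lemma}

\begin{proof}
The map $\theta\mapsto\chi_\theta$ is a Borel homomorphism from the circle group
to a separable topological group. It is therefore
continuous~\cite[Theorem~9.10]{Ke}. So the $\chi_\theta$ are uniformly
quasisymmetric, and the functions $\log\chi_\theta'$ are bounded in $H^{1/2}$.
In terms of lifts,
$$
\frac1{2\pi}\int_0^{2\pi}\chi_\theta(x)\,d\theta
=\frac1{2\pi}\int_0^{2\pi}\chi\bigl(\chi^{-1}(x)+\theta\bigr)\,d\theta
=\chi^{-1}(x)+\text{const}.
$$
Hence $\chi^{-1}$ is quasisymmetric and absolutely continuous, with a.e.\
positive derivative. The same is then true of $\chi$.

Let $u=\log\chi'$. Differentiating $\chi\circ R_\theta=\chi_\theta\circ\chi$
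gives
$$
u(\cdot+\theta)-u=(\log\chi_\theta')\circ\chi .
$$
Composition with a quasisymmetric map is bounded for the $H^{1/2}$ seminorm,
since Dirichlet integrals are quasi-invariant under quasiconformal maps. So
these differences have bounded seminorms. They have mean zero, as one sees by
truncating $u$ and using dominated convergence. They are thus bounded in $L^2$,
and $u\in L^2$ by Fubini's theorem. Averaging the bound
$\sum_n|n|\,|e^{in\theta}-1|^2|\hat u_n|^2\le C$ over $\theta$ gives
$u\in H^{1/2}$.
\end{proof}

\begin{theorem}\label{t.main}
Let $\pp$ be the SLE$(\kappa)$ welding, $\kappa\in(0,4]$, and let
$\phi_1,\phi_2$ be orientation preserving homeomorphisms of $\T$. If both belong
to the Weil--Petersson class, then the laws of $\phi_1\circ\pp\circ\phi_2$ and
$\pp$ are equivalent. Otherwise, these laws are mutually singular.
\end{theorem}

\begin{proof}
The case $\phi_1=\id$ is given by Theorems~\ref{t.wp}, \ref{t.qs}
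and~\ref{t.rough}. The case $\phi_2=\id$ follows, since $\pp^{-1}$ has the law
of $\pp$. Applying these two cases in turn gives equivalence when
$\phi_1,\phi_2\in\WP$.

Conversely, suppose that the two laws are not singular. Let $\mathbf Q$ be the
law of $\phi_1\circ\pp$ and let $\chi=\phi_2^{-1}$. Then the measure
$\mathbf Q\wedge\P^\chi$ has some mass $\delta>0$. Since $\mathbf Q$ is
invariant under composition with rotations on the right,
$\mathbf Q\wedge\P^{\chi\circ R_\theta}$ has mass $\delta$ for every $\theta$.
So at most $1/\delta$ of the measures $\P^{\chi\circ R_\theta}$ can be pairwise
singular.

By the one-sided case, $\P^{\chi\circ R_\theta}$ and
$\P^{\chi\circ R_{\theta'}}$ are singular unless $\theta-\theta'$ belongs to the
subgroup $\{\theta:\chi\circ R_\theta\circ\chi^{-1}\in\WP\}$. This subgroup
therefore has finite index. The circle group is divisible, so it has no proper
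subgroup of finite index. By Lemma~\ref{l.conj}, $\chi\in\WP$, and hence
$\phi_2\in\WP$. Then $\P^\chi$ is equivalent to $\P$, so $\mathbf Q$ is not
singular to $\P$. The one-sided case gives $\phi_1\in\WP$.
\end{proof}

\end{document}
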